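# Dimension-free minimax rates for log-concave densities and convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the minimax risk of log-concave density estimation on $\mathbb R^d$ up to universal constants, for every sample size $n$. It is $n^{-2/(d+1)}$ in squared Hellinger distance for $d\ge3$, and $n^{-2/(d+4)}$ in total variation for $d\ge1$. In particular, $2^{\Theta(d)}$ samples are necessary and sufficient to learn a log-concave density, or a convex body, to small constant error. The maximum likelihood estimator needs $d^{\Omega(d)}$ samples, so it is not sample-optimal in high dimension. The main ingredient is a dimension-free form of Bronshtein's entropy bound for convex sets.

## 1. Introduction

Let $\mathcal F_d$ be the class of upper semicontinuous log-concave densities on $\mathbb R^d$, and let $\mathcal U_d\subset\mathcal F_d$ consist of the uniform densities on convex bodies. Write $h^2(f,g)=\frac12\int(\sqrt f-\sqrt g)^2$ and $\mathrm{TV}(f,g)=\frac12\int|f-g|$. The minimax risk from $n$ independent samples is
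$$\mathcal R_n(\mathcal F,\text{loss})=\inf_{\hat f}\sup_{f\in\mathcal F}\mathbb E\,\text{loss}(\hat f,f).$$
Throughout, $c,C$ and the constants in $\asymp$ are positive and **universal**. Other dependence is shown by subscripts.

### Previous results

Axelrod and Valiant [AV], and then [ADSSV], showed how to compute the log-concave maximum likelihood estimator (MLE) in polynomial time. A main motivation was that the MLE is nearly sample-optimal in each fixed dimension.

After work in [KS, DKS, CDSS], the best bounds I know are those of Kur, Dagan and Rakhlin [KDR]:
$$c\,n^{-\frac2{d+1}}\le\mathcal R_n(\mathcal F_d,h^2)\le C_d\,n^{-\frac2{d+1}}\log n\qquad(d\ge4),$$
$$c^d\,n^{-\frac2{d+4}}\le\mathcal R_n(\mathcal F_d,\mathrm{TV})\le C_d\,n^{-\frac2{d+4}}(\log n)^{\frac{d(d+1)}{d+4}}\qquad(d\ge2,\ n\text{ large}).$$
The first upper bound is attained by the MLE.

For learning a convex body to constant error, Goyal and Rademacher [GR] proved that $2^{\Omega(\sqrt d)}$ samples are necessary, and [KDR] improved this to $2^{\Omega(d)}$. The convex hull of the sample has the optimal rate in each fixed dimension (see [Bru]), but it needs $d^{\Omega(d)}$ samples. To my knowledge, no $2^{O(d)}$ upper bound was known.

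### New results

**Theorem 1.** For all $n\ge1$, with universal constants:

* (a) $\mathcal R_n(\mathcal F_d,h^2)\asymp n^{-2/(d+1)}$ for all $d\ge3$.
* (b) $\mathcal R_n(\mathcal F_d,\mathrm{TV})\asymp n^{-2/(d+4)}$ for all $d\ge1$.
* (c) $\mathcal R_n(\mathcal U_d,\mathrm{TV})\asymp\mathcal R_n(\mathcal U_d,h^2)\asymp n^{-2/(d+1)}$ for all $d\ge2$.

The upper bounds are attained by estimators with values in the class.

Thus, for $\varepsilon\le c$, the sample complexity is $(\Theta(1)/\varepsilon)^{(d+1)/2}$ in (a) and (c), and $(\Theta(1)/\varepsilon)^{(d+4)/2}$ in (b).

The upper bounds remove both the logarithmic factors and all dependence of the constants on $d$. The lower bound in (b) removes the factor $c^d$. The lower bounds in (a) and (c) are due to [KDR]. The case $d=1$ of (b) is known, and the case $d=3$ of (a) follows from the entropy bound in [KS].

**Corollary 2.** For $d\ge3$ and $\varepsilon\le c$, the MLE needs at least $(cd)^{(d+1)/2}$ times the optimal number of samples to reach worst-case squared Hellinger risk $\varepsilon$.

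Let $B$ be the Euclidean unit ball and $|\cdot|$ volume. The upper bounds come from the following geometric theorem.

**Theorem 3.** Let $d\ge2$, $R\ge2$ and $\varepsilon>0$. The convex subsets of $RB\subset\mathbb R^d$ of volume at most $1$ can be partitioned into at most
$$\exp\big((C/\varepsilon)^{(d-1)/2}+Cd^3\log R\big)$$
classes so that $|L\triangle L'|\le\varepsilon$ within each class.

The exponent $(d-1)/2$ is Bronshtein's [Br]. The new point is that $C$ is universal. Passing through the Hausdorff distance loses a factor $d$ in $C$, because dilation by $1+\varepsilon/d$ already changes the volume by about $\varepsilon$.

The estimators here select from a finite net and are not computationally efficient. Whether these rates can be attained in time polynomial in $n$ and $d$ is left open. Part (a) makes no claim for $d=2$.

### Method

The core is Proposition 5: if a random convex body fluctuates appreciably in symmetric difference, then some linear statistic $\int_L\varphi$ has variance at least $C^{-d}$.

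Its proof uses a heat flow for which linear functions are eigenfunctions, so that convex functions change slowly. This use of moment maps goes back to Klartag [Kl] and Fathi [Fa]. Differences between bodies that occur only rarely at each given point are detected by interpolating along an optimal transport, in the spirit of the generalized geodesics of [AGS]. An entropy-penalized tilt, related to pinning arguments (see [El]), turns the variance bound into a packing bound. A separate argument gives the exact exponent for very small $\varepsilon$.

### Tools

Besides textbook convexity and the geometric results stated in Section 2, we use the following.

* **(T1) Slicing [KL].** A log-concave random vector with differential entropy $\mathrm{Ent}$ satisfies $\det\mathrm{Cov}\le C^de^{2\,\mathrm{Ent}}$.
* **(T2) Paouris [Pa].** If $X$ is isotropic and log-concave, then $\mathbb P(|X|\ge Cs\sqrt d)\le e^{-s\sqrt d}$ for $s\ge1$.
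* **(T3) Functional Santaló [AKM].** If $e^{-\phi}$ is a centered log-concave density and $\phi^*$ is the Legendre transform of $\phi$, then $\int e^{-\phi^*}\le(2\pi)^d$.
* **(T4) Milman–Pajor [MP].** If a convex body $L$ has centroid $0$, then $|L\cap-L|\ge2^{-d}|L|$.
* **(T5) Density bounds [LV].** An isotropic $f\in\mathcal F_d$ satisfies $f\ge2^{-8d}$ on $B/9$ and $f\le2^{8d}d^{d/2}$ everywhere. For $d=1$, $f\le1$.
* **(T6) Selection [Bi, DL].** Given densities $f_1,\dots,f_N$, $N\ge2$, and $n$ samples from $f$, one can select $\hat f$ among them with $\mathbb Eh^2(\hat f,f)\le C(\min_ih^2(f_i,f)+n^{-1}\log N)$. One can also select $\hat f$ with $\mathbb E\,\mathrm{TV}(\hat f,f)\le C(\min_i\mathrm{TV}(f_i,f)+\sqrt{n^{-1}\log N})$.

## 2. A heat flow on a polytope

In Sections 2–4, $d\ge2$. Call a polytope *admissible* if it has volume $1$ and centroid $0$, and is a translate of a dilate of a simple lattice polytope. Every convex body of volume $1$ and centroid $0$ is a Hausdorff limit of admissible polytopes.

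**Lemma 4.** For each admissible $\Omega$ there is a semigroup $P_t$ on $L^2(\Omega)$, with symmetric Markov kernels $p_t$ and an orthonormal eigenbasis $P_t\varphi_j=e^{-\lambda_jt}\varphi_j$, such that:

1. $\int x\,p_t(z,x)\,dx=e^{-t}z$.
2. For $A\ge1$ and $k\ge d$ there is $\Omega_0\subset\Omega$ with
$$|\Omega\setminus\Omega_0|\le(2d)^{-A},\qquad\int_{\Omega_0}\sum_{\lambda_j\le k}\varphi_j^2\le(C_Ak/d)^{d/2}.$$

*Proof.* By a theorem of Legendre [Le], building on Wang–Zhu, $\Omega$ is the moment polytope of a compact toric Kähler–Einstein orbifold of real dimension $2d$ with positive Ricci curvature. Over the interior of $\Omega$ the metric is
$$G_{ij}\,dx_i\,dx_j+G^{ij}\,d\vartheta_i\,d\vartheta_j,\qquad G=\nabla^2\psi,$$
where $(G^{ij})=G^{-1}$ and $\nabla\psi$ is a diffeomorphism onto $\mathbb R^d$. After rescaling the metric and adding a constant to $\psi$, the Einstein equation is
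$$\log\det G=\langle x,\nabla\psi\rangle-\psi.\tag{1}$$

The volume form projects to a multiple of Lebesgue measure on $\Omega$. Let $P_t$ be the heat semigroup on torus-invariant functions, where the Laplacian is $\Delta u=\partial_i(G^{ij}\partial_ju)$. By (1),
$$\Delta x_j=\partial_iG^{ij}=-G^{ij}\partial_i\log\det G=-x_j.$$
This proves the first assertion.

Put $y=\nabla\psi(x)$. By Cauchy–Schwarz, the segment from $x$ to $x'$ at constant $\vartheta$ has squared length at most $\langle x-x',y-y'\rangle$. The Li–Yau Harnack inequality [LY] for nonnegative Ricci curvature in dimension $2d$ therefore gives
$$p_t(x,x)\le2^d\exp\Big(\frac{\langle x-x',y-y'\rangle}{4t}\Big)\,p_{2t}(x',x).\tag{2}$$
Its maximum-principle proof applies in orbifold charts; see also [GKMS, GM].

Let $x$ be uniform on $\Omega$. By (1), $y$ has the log-concave density $e^{-\phi}$ with $\phi=\psi^*$. Adding a linear function to $\psi$, we may assume $\mathbb Ey=0$. Since $x=\nabla\phi(y)$, integration by parts gives $\mathbb E\,xy^T=I$. Hence, by Jensen's inequality and (T3),
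$$\mathrm{Ent}(y)=\mathbb E\phi(y)=d-\mathbb E\psi(x)\le d+\log\int_\Omega e^{-\psi}\le Cd.$$
As $\mathrm{Ent}(x)=0$, (T1) gives $\det\mathrm{Cov}(x)\det\mathrm{Cov}(y)\le C^d$.

Choose a matrix $S$ so that $\tilde x=Sx$ and $\tilde y=S^{-T}y$ have the same covariance $\Sigma$. Then $\det\Sigma\le C^d$. Also $\Sigma\succeq I$, by $\mathbb E\,\tilde x\tilde y^T=I$ and Cauchy–Schwarz. By (T2), the set
$$\Omega_0=\{x:\tilde x+\tilde y\in C_A\sqrt d\,\Sigma^{1/2}B\}$$
has complement of volume at most $(2d)^{-A}$.

Take $t=d/k\le1$. Partition $\Omega_0$ according to which cube of a grid of side $2\sqrt t$ contains $\tilde x+\tilde y$. The relevant cubes lie in $(C_A+2)\sqrt d\,\Sigma^{1/2}B$, so there are at most $(C_A/t)^{d/2}$ parts, after enlarging $C_A$.

Within a part $E$, the inequality $\langle u,v\rangle\le|u+v|^2/4$ gives $\langle x-x',y-y'\rangle\le td$. Integrating (2) over $x'\in E$ gives $p_t(x,x)|E|\le3^d$ for $x\in E$. Finally,
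$$\sum_{\lambda_j\le k}\varphi_j(x)^2\le e^{kt}p_t(x,x)=e^dp_t(x,x).$$
Integrate over each part and sum. ∎

We record two consequences. Let $b$ be convex and Lipschitz with $\langle x,\nabla b(x)\rangle\ge0$ almost everywhere, and put
$$J(b)=\int_\Omega\langle x,\nabla b\rangle,\qquad\mathsf D_b(x,z)=b(x)-b(z)-\langle\nabla b(z),x-z\rangle\ge0.$$
By the first assertion,
$$\int\mathsf D_b(x,z)\,p_t(z,x)\,dx=P_tb(z)-b(z)+(1-e^{-t})\langle z,\nabla b(z)\rangle.$$
The left side is nonnegative and $\int(P_tb-b)=0$. Therefore
$$\iint\mathsf D_b\,p_t\le tJ(b),\qquad\|b-P_tb\|_1\le2tJ(b).\tag{3}$$

Next, say that a random function $v$ has *covariance at most $\eta$* if $\mathrm{Var}\langle v,\varphi\rangle\le\eta\|\varphi\|_2^2$ for all $\varphi\in L^2$. Let $\Pi$ be the projection onto the eigenvalues $\lambda_j>k$, and let $N=(C_Ak/d)^{d/2}$. Split $v$ at frequency $k$, and test the low part against $\sum_{\lambda_j\le k}e^{-\lambda_jt}\varphi_j(x)\varphi_j$. For $t\ge0$ this gives
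$$\int_{\Omega_0}\mathrm{Var}\big(P_tv(x)\big)\,dx\le2N\eta+2e^{-2kt}\,\mathbb E\|\Pi v\|_2^2.\tag{4}$$

## 3. The covariance of a random convex body

**Proposition 5.** Let $L$ be a random admissible polytope with finitely many values, any two of which satisfy $L'\subset4L$. Let $\tau=\mathbb E|L'\setminus L|$, where $L'$ is an independent copy. Suppose that $\mathbf 1_L$ has covariance at most $\eta$ and that $\tau\ge(2d)^{-A}$. Then $\eta\ge(\tau/C_A)^{d/2}$.

*Proof.* Let $L,K,\Omega$ be independent copies. Define
$$a_L(x)=d(\|x\|_L-1),\qquad\theta(x)=\mathbb P(x\in L),\qquad T(s)=\mathbb E|\Omega\cap\{a_L>s\}|,$$
where $\|\cdot\|_L$ is the gauge of $L$.

**Step 0: choosing a scale.** The function $T$ is continuous and nonincreasing, with $T(0)=\tau$ and $T(3d)=0$. Also $T(0)-T(s)\le(1+s/d)^d-1\le e^s-1$, so $T(\tau/4)\ge\tau/2$. Let $r>0$ maximize $sT(s)$, and put $\mu=T(r)$. Then
$$r\mu\ge\tau^2/8,\qquad\tau/8\le r\le3d,\qquad T(r/2)\le2\mu,\qquad T(2r)\le\mu/2.\tag{5}$$
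Set
$$q=8r/\tau\ge1,\qquad W=4(e^{2r}-1)/\mu,\qquad\rho=\tau/200,\qquad b_L=(a_L-r/2)_+.$$
By (5), $W\le8re^{2r}/\mu\le q^2e^{q/4}\le e^q$. By homogeneity of the gauge, $0\le\langle x,\nabla b_L\rangle\le4d\,\mathbf 1\{a_L>r/2\}$ on $\Omega$. Thus
$$\mathbb EJ(b_L)=\mathbb EJ(b_K)\le8d\mu.\tag{6}$$

Apply Lemma 4 to $\Omega$ with $k=Md/\tau$ and exceptional volume at most $\zeta=(2d)^{-A'}$. The large constants $M$ and $A'$ are chosen at the end. Put
$$N=(C_{A'}k/d)^{d/2},\qquad\eta_1=\eta\max(9d^24^d,W^2).$$
We will bound the quantity
$$\delta=\mathbb E\,\big|\{x\in\Omega:|b_L(x)-b_K(x)|>\rho\}\big|$$
from above and from below.

**Step 1: the upper bound.** Fix $K$ and $\Omega$. Let $v_L$ be $b_L-b_K$ truncated to $[-\rho,\rho]$. Then $v_L(x)=\chi_x(a_L(x))$, where $\chi_x$ does not depend on $L$, is $1$-Lipschitz, and is constant on $(-\infty,0]$. So, on $\Omega$,
$$v_L(x)=\chi_x(3d)-\int_0^{3d}\chi_x'(s)\,\mathbf 1_{(1+s/d)L}(x)\,ds.$$
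Each of these dilated indicators has covariance at most $4^d\eta$. By Minkowski's inequality, $v_L$ has covariance at most $\eta_1$.

For any $u,v$,
$$\langle u,(I-P_t)v\rangle=\tfrac12\iint\big(u(x)-u(z)\big)\big(v(x)-v(z)\big)\,p_t.$$
Since truncation is monotone and $1$-Lipschitz,
$$\|\Pi v_L\|_2^2\le2\langle v_L,(I-P_{1/k})v_L\rangle\le2\langle v_L,(I-P_{1/k})(b_L-b_K)\rangle.$$
By (3) and (6), the expectation of this over $L,K,\Omega$ is at most $64\rho d\mu/k$.

For fixed $x$, consider three independent copies of $b_L(x)$. Suppose their range exceeds $\rho$ and $b_K(x)$ is the middle one. Then the truncations of the other two around $b_K(x)$ differ by at least $\rho$. By exchangeability,
$$\mathbb E_K\mathrm{Var}_L\,v_L(x)\ge\tfrac16\rho^2\,\mathbb P\big(|b_L(x)-b_K(x)|>\rho\big).$$
Integrate over $\Omega$, using (4) with $t=0$ on $\Omega_0$ and $\mathrm{Var}\,v_L\le\rho^2$ elsewhere. This yields
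$$\delta\le6\zeta+12N\eta_1/\rho^2+C\mu/M.\tag{7}$$

**Step 2: a coupling.** Define
$$\Gamma=\{r<a_K\le2r\}\cap\{\theta\ge1/W\},\qquad w=\mathbf 1_{\Gamma\cap L}/\theta.$$
The shell $\{r<a_K\le2r\}$ has volume at most $e^{2r}-1$. Hence, by (5) and the definition of $W$,
$$\mu/4\le\mathbb E|\Gamma\cap\Omega|=\mathbb E\int_\Gamma\theta\le\mu.$$
Regard $w$ as a function on $\Omega$. For fixed $K$ and $\Omega$ we have $0\le w\le W$ and $\mathbb E_Lw=\mathbf 1_\Gamma$, and $w$ has covariance at most $\eta_1$.

Take $t=5q/k=40r/(Md)$. Define a measure on $\Omega\times\Omega$ by
$$\gamma(dz,dx)=\mathbf 1\{P_tw(z)\le2,\ b_L(z)\le b_K(z)+\rho\}\;p_t(z,x)\,w(x)\,dz\,dx.$$
Without the indicator, its expected mass would be at least $\mu/4$.

Where $P_tw>2$ we have $P_tw\le2(P_tw-P_t\mathbf 1_\Gamma)^2$. Use this and (4) on $\Omega_0$, and use $\mathbb E_LP_tw\le1$ elsewhere. The first condition in the indicator then removes expected mass at most
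$$\zeta+4N\eta_1+4e^{-2kt}W\mu\le\zeta+4N\eta_1+\mu/100,$$
because $e^{-2kt}W\le e^{-9q}$. The second condition removes at most a further $2\delta$. So the total mass $\|\gamma\|$ satisfies
$$\mathbb E\|\gamma\|\ge\mu/5-2\delta-\zeta-4N\eta_1.\tag{8}$$
Since $\mathbb E_Lw\le1$ and $\mathsf D_{b_K}$ does not depend on $L$, (3) and (6) also give
$$\mathbb E\int\mathsf D_{b_K}(x,z)\,d\gamma\le8d\mu t=320\,r\mu/M.\tag{9}$$

**Step 3: interpolation.** We claim that, for every $L,K,\Omega$,
$$4\,\big|\{x\in\Omega:b_K-b_L>\rho\}\big|\ge\|\gamma\|-\frac4r\int\mathsf D_{b_K}\,d\gamma.\tag{10}$$
Let $\alpha$ and $\beta$ be the $z$- and $x$-marginals of $\gamma$. The density of $\alpha$ is at most $2$. The density of $\beta$ is at most $W$, and $\beta$ is carried by $\Gamma\cap L\cap\Omega$, where $b_L=0$ and $b_K>r/2$.

Write $b_K=\max_i\ell_i$, with finitely many affine functions $\ell_i$ having distinct gradients $y_i$. Let $Z_i$ be the open set where $\ell_i$ is the unique maximum. For $z\in Z_i$ we have $\mathsf D_{b_K}(x,z)=b_K(x)-\ell_i(x)$.

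By Brenier's theorem, the gradient of a convex function pushes $\beta$ to the measure with mass $\alpha(Z_i)$ at $y_i$, and it maximizes $\int\langle x,y\rangle$ among all couplings of these two measures. Let $X_i$ be the preimage of $y_i$. Then $\beta(X_i)=\alpha(Z_i)$. Comparison with the coupling induced by $\gamma$ gives
$$\sum_i\int_{X_i}(b_K-\ell_i)\,d\beta\le\int\mathsf D_{b_K}\,d\gamma.$$
Put
$$X_i'=X_i\cap L\cap\Omega\cap\{\ell_i\ge r/4\},\qquad Z_i'=Z_i\cap\Omega\cap\{b_L\le b_K+\rho\}.$$
By Markov's inequality, $\sum_i\beta(X_i')$ is at least the right side of (10).

Let $\lambda=1/(2q)$ and $Y_i=(1-\lambda)Z_i'+\lambda X_i'\subset\Omega$. These sets have three properties.

* *They are disjoint.* Take $z\in Z_i$, $z'\in Z_j$, $x\in X_i$, $x'\in X_j$ with $i\ne j$. Then $\langle z-z',y_i-y_j\rangle>0$ and $\langle x-x',y_i-y_j\rangle\ge0$, so the two convex combinations differ.
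* *They are large.* We have $|Z_i'|\ge\alpha(Z_i)/2\ge\beta(X_i')/2$ and $|X_i'|\ge\beta(X_i')/W$. Since $W^\lambda\le e^{1/2}$, Brunn–Minkowski gives $|Y_i|\ge|Z_i'|^{1-\lambda}|X_i'|^\lambda\ge\beta(X_i')/4$.
* *They lie in $\{b_K-b_L>\rho\}$.* At the point $(1-\lambda)z+\lambda x$, convexity gives $b_L\le(1-\lambda)\ell_i(z)+\rho$, while $b_K\ge\ell_i\ge(1-\lambda)\ell_i(z)+\lambda r/4$. Finally $\lambda r/4=\tau/64>2\rho$.

This proves (10).

**Step 4: conclusion.** Take expectations in (10), and use (8), (9) and then (7):
$$\mu/5\le6\delta+\zeta+4N\eta_1+C\mu/M\le C\big(\zeta+N\eta_1/\tau^2+\mu/M\big).$$
By (5), $\mu\ge\tau^2/(24d)$. Choose $M$ universal and $A'=A'(A)$ so large that the first and last terms on the right total at most $\mu/10$. Then $N\eta_1\ge c\tau^2\mu$.

Now $W\le4e^{6d}/\mu$, and every fixed power of $d/\tau$ is at most $C_A^d$. Therefore $\eta\ge C_A^{-d}/N\ge(\tau/C_A)^{d/2}$, after enlarging $C_A$. ∎

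## 4. The entropy of convex sets

Put $D=d^3$. Let $\mathcal N$ be the class of convex bodies of volume $1$ and centroid $0$ with $D^{-1}B\subset L\subset DB$. Every convex body is an affine image of a member of $\mathcal N$. To see this, center it, note that $L/d\subset L\cap-L$, and apply John's theorem to $L\cap-L$.

Let $\mathsf P(\varepsilon)$ be the largest size of a subset of $\mathcal N$ that is $\varepsilon$-separated in symmetric difference. Our goal is
$$\log\mathsf P(\varepsilon)\le(C/\varepsilon)^{(d-1)/2}\qquad(0<\varepsilon\le1).\tag{11}$$

**Lemma 6.** For $0<\sigma\le1/2$, $\mathcal N$ splits into at most $\exp((C/\sigma)^{2d})$ classes, within each of which $(1-\sigma)L\subset L'$.

*Proof.* Let $Q=L\cap-L$. By (T4) and volume comparison, $L$ has a $(\sigma/3)$-net in the norm $\|\cdot\|_Q$ with at most $(13/\sigma)^d$ points. Replace each net point $x$ by a point of the grid $\frac{\sigma}{3D\sqrt d}\mathbb Z^d$ lying in $(1-\sigma/3)x+(\sigma/3)Q\subset L$.

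The convex hull $P$ of the new points satisfies $P\subset L\subset P+\sigma L$. Comparing support functions gives $(1-\sigma)L\subset P$. Classify $L$ by $P$. The logarithm of the number of choices is at most $(13/\sigma)^d\cdot Cd\log(d/\sigma)$. ∎

### 4.1 Moderate accuracy

**Lemma 7.** If $(2d)^{-A}\le\varepsilon\le1$, then $\log\mathsf P(\varepsilon)\le(C_A/\varepsilon)^{(d-1)/2}$.

*Proof.* By Lemma 6 with $\sigma=1/2$ and approximation, it suffices to bound the size of a finite $(\varepsilon/2)$-separated family $\mathcal L$ of admissible polytopes with $L'\subset4L$ for all pairs.

For $0<\eta\le1$, let $\pi$ be a probability vector on $\mathcal L$ that maximizes
$$\|\mathbb E_\pi\mathbf 1_L\|_2^2+2\eta H(\pi),$$
where $H$ is Shannon entropy. The maximizer has full support, because $H$ has infinite inward derivative at the boundary of the simplex. The second derivative along $\pi(1+sg)$, with $\mathbb E_\pi g=0$, gives
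$$\|\mathbb E_\pi\,g\mathbf 1_L\|_2^2\le\eta\,\mathbb E_\pi g^2.$$
By duality, $\mathbf 1_L$ has covariance at most $\eta$ under $\pi$.

Comparison with the uniform distribution gives $H(\pi)\ge\log\#\mathcal L-1/(2\eta)$. On the other hand, $H(\pi)\le\log2+(1-\max\pi)\log\#\mathcal L$.

Suppose $\log\#\mathcal L\ge4/\eta$. Then $\max\pi\le1/2$, so
$$\tau=\tfrac12\mathbb E|L\triangle L'|\ge\varepsilon/8\ge(2d)^{-A-2}.$$
This contradicts Proposition 5 if $\eta=(\varepsilon/C_A)^{d/2}$ with $C_A$ large. Thus $\log\#\mathcal L\le4(C_A/\varepsilon)^{d/2}$. In the given range $\varepsilon^{-1/2}\le C_A^d$, which gives the stated exponent. ∎

### 4.2 High accuracy

**Lemma 8.** There is a universal $A$ such that the following holds for $\varepsilon\le(2d)^{-A}$. Suppose $\mathcal L\subset\mathcal N$ is finite, and distinct $L,L'\in\mathcal L$ satisfy $\varepsilon\le|L\triangle L'|\le4\varepsilon$ and $(1-1/d)L\subset L'$. Then $\log\#\mathcal L\le(C/\varepsilon)^{(d-1)/2}$.

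*Proof.* Put $m=d-1$. After an arbitrarily small perturbation, which affects only constants, the gauges $g_L=\|\cdot\|_L$ are smooth away from $0$. Their mean $g$ over $\mathcal L$ is the gauge of a body $K$. We have $|K|\le C$ and, by the Blaschke–Santaló inequality, $|K^\circ|\le(C/d)^d$.

Since $(g_L/g)^{d+1}\asymp1$,
$$|L\triangle L'|=\frac1d\int_{S^{d-1}}|g_L^{-d}-g_{L'}^{-d}|\asymp\int_{S^{d-1}}|g_L-g_{L'}|\,g^{-d-1}.\tag{12}$$
In particular $\int|g_L-g|\,g^{-d-1}\le C\varepsilon$. These integrands are homogeneous of degree $-d$, so we may integrate over the two hyperplanes $\{(\xi,\pm1):\xi\in\mathbb R^m\}$ instead of the sphere.

**Cells.** Let $\kappa$ be a small universal constant, fixed below. Unsubscripted constants in this proof do not depend on $\kappa$ until it is fixed. Put $R=d/\kappa$ and $\ell=(dD)^{-2}$.

Rotate the coordinates uniformly at random. In each of the two hyperplanes take a uniformly shifted grid of cubes of side $\ell$, and keep the cubes whose centers satisfy $|\xi|\le R$. Define
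$$H(\xi)=\big(\text{average of }\nabla_\xi^2g\text{ over the cube of side }\ell\text{ centered at }\xi\big)+I/(DR).$$
Let $g_Q$ and $H_Q$ denote the values at the center of a kept cube $Q$. Since $g$ is $D$-Lipschitz and $1/D\le g_Q\le2DR$, we have $|g/g_Q-1|\le1/(2d)$ on $Q$.

For each $Q$, tile its hyperplane by translates of
$$(\varepsilon g_Q/d)^{1/2}\,H_Q^{-1/2}\,[0,1]^m,$$
and call the tiles contained in $Q$ *cells*. Their diameter is at most $DR\sqrt{2\varepsilon}\le\kappa\ell/d$, provided $A$ is large in terms of $\kappa$.

A fixed direction can miss all cells only if its coordinate satisfies $|\xi|>R-1$, or lies within $\kappa\ell/d$ of the boundary of a cube. This has probability at most $C\kappa$.

By Cauchy–Schwarz, the expected number of cells in one hyperplane is at most
$$\Big(\frac d\varepsilon\Big)^{m/2}\int_{|\xi|\le R}g^{-m/2}\sqrt{\det H}\le\Big(\frac d\varepsilon\Big)^{m/2}\Big(\int_{|\xi|\le R}g^{-m}\Big)^{1/2}\Big(\int_{|\xi|\le R}\det H\Big)^{1/2}.$$
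The first integral on the right is at most $2DR\int g^{-d}\le2DR\,d|K|$.

For the second, $H$ is the Hessian of a strictly convex function. Because $\nabla g\in K^\circ$ and $K^\circ\supset B/D$, the gradient of this function maps $\{|\xi|\le R\}$ into twice the projection of $K^\circ$ onto $\mathbb R^m$. That projection has volume at most $dD|K^\circ|$, by Steiner symmetrization in the last coordinate. So the second integral is at most $2^mdD\,(C/d)^d$.

By Markov's inequality, we can fix the rotation and the shifts so that:

* the number of cells is $N\le(C_\kappa/\varepsilon)^{m/2}$;
* the mean over $\mathcal L$ of the integral of $|g_L-g|\,g^{-d-1}$ outside the cells is at most $C\kappa\varepsilon$.

**A first-derivative bound.** On the cells in $Q$, put $u_L=d(g_L-g)/g_Q$, and let $\nu$ be the measure with density $g_Q^{-d}/d$. The total mass of $\nu$ is at most $C$. All norms below refer to $\nu$. We have $\|u_L\|_1\le C\varepsilon$.

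Let $\partial_i$ denote derivatives in each cell's own coordinates $[0,1]^m$. Then
$$\sum_i\partial_i^2(d\cdot g/g_Q)=\varepsilon\,\mathrm{tr}(H_Q^{-1}\nabla_\xi^2g).$$
The right side is nonnegative and has average at most $\varepsilon m$ on $Q$. By convexity, $|\partial_i^2(g_L-g)|\le\partial_i^2g_L+\partial_i^2g$. Hence the mean over $\mathcal L$ of $\sum_i\|\partial_i^2u_L\|_1$ is at most $C\varepsilon m$.

Now use the inequality $\int_0^1|v'|\le C\int_0^1(|v|+|v''|)$ and Markov's inequality. At least half of the $L\in\mathcal L$ satisfy
$$\frac1m\sum_i\|\partial_iu_L\|_1\le C\varepsilon\tag{13}$$
and also have integral at most $C\kappa\varepsilon$ outside the cells. Keep only these $L$. By (12), we can fix $\kappa$ so small that $\|u_L-u_{L'}\|_1\ge c\varepsilon$ for distinct kept members.

**Reduction to a subspace.** Let $F_L=\mathrm{sign}(u_L)\sqrt{|u_L|}$. For real numbers $u,u'$ with signed square roots $F,F'$,
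$$\tfrac12(F-F')^2\le|u-u'|\le|F-F'|\,(|F|+|F'|).\tag{14}$$
So the functions $F_L$ have $L^2$ norm at most $C\sqrt\varepsilon$ and are $c\sqrt\varepsilon$-separated in $L^2$.

In each cell, let $E_{i,j}$ average the $i$-th coordinate over dyadic intervals of length $2^{-j}$, and put $E_{i,-1}=0$. Write the variance on each interval as half the mean squared difference of two independent values. Then (14) gives
$$\|F_L-E_{i,j}F_L\|_2^2\le2^{-j}\|\partial_iu_L\|_1\qquad(j\ge0).$$

The projections $\prod_i(E_{i,j_i}-E_{i,j_i-1})$, with $j_i\ge0$, decompose $L^2$ into orthogonal Haar blocks of dimension at most $N2^{\sum j_i}$. For an integer $j_0$, let $\mathcal V$ be the sum of the blocks with $\sum_ij_i\le(j_0+1)m$. Then
$$\dim\mathcal V\le N2^{(j_0+1)m}\binom{(j_0+2)m}{m}\le N2^{(2j_0+3)m}.$$
Every omitted block has $\sum_i(j_i-j_0)_+>m$. Therefore, by (13),
$$\mathrm{dist}(F_L,\mathcal V)^2\le\frac1m\sum_i\sum_{j\ge j_0}\|F_L-E_{i,j}F_L\|_2^2\le C2^{-j_0}\varepsilon.$$
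For a large universal $j_0$, the projections of the $F_L$ onto $\mathcal V$ remain $c\sqrt\varepsilon$-separated in a ball of radius $C\sqrt\varepsilon$. So there are at most $C^{\dim\mathcal V}$ of them. ∎

### 4.3 Proof of Theorem 3

Fix $A$ as in Lemma 8, and let $\varepsilon\le(2d)^{-A}$. Cover $\mathcal N$ by $\mathsf P(2\varepsilon)$ balls of radius $2\varepsilon$, and split each by Lemma 6 with $\sigma=1/d$. Lemma 8 gives
$$\log\mathsf P(\varepsilon)\le\log\mathsf P(2\varepsilon)+(Cd)^{2d}+(C/\varepsilon)^{(d-1)/2}.$$
Enlarging $A$ makes the middle term at most $\varepsilon^{-(d-1)/2}$. Iterate until Lemma 7 applies, and sum the geometric series. This proves (11).

By Steiner's formula, convex subsets of $RB$, $R\ge1$, at Hausdorff distance $\sigma\le1$ satisfy
$$|L\triangle L'|\le\sigma(CR)^d.\tag{15}$$

Let $\varepsilon\le1$. The sets of volume less than $\varepsilon$ form one class. Any other set in Theorem 3 equals, up to its boundary, $S(L_0)$, where $L_0\in\mathcal N$ and $S$ is affine. Here $|\det S|\le1$, and the coefficients of $S$ are at most $2RD$ in absolute value.

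Record a member of an $\varepsilon$-net of $\mathcal N$ nearest to $L_0$. Also record the $d^2+d$ coefficients of $S$ to precision $\varepsilon(dR)^{-Cd}$. By (15), sets with the same record are within $C\varepsilon$. By (11), the logarithm of the number of records is at most
$$(C/\varepsilon)^{(d-1)/2}+Cd^3\log(dR/\varepsilon).$$
The term $d^3\log(d/\varepsilon)$ is absorbed into the first term. Rescaling $\varepsilon$ finishes the proof, since a single class suffices for $\varepsilon\ge2$. ∎

## 5. The upper bounds in Theorem 1

Let $0<\varepsilon\le1/2$. We write $\Lambda$ for positive quantities bounded by $(2d\log(2/\varepsilon))^C$. A *code* for a class of densities is a finite partition of it, and its *length* is the logarithm of the number of parts.

**Lemma 9.** The isotropic densities admit the following codes:

1. in $\mathcal F_d$, $d\ge1$: length $(C/\varepsilon)^{d/2}$, with $\mathrm{TV}\le C\varepsilon$ within each part;
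2. in $\mathcal F_d$, $d\ge3$, and in $\mathcal U_d$, $d\ge2$: length $(C/\varepsilon)^{(d-1)/2}$, with $h^2\le C\varepsilon$ within each part.

The same holds for the class of all their images under maps $x\mapsto Sx+b$ with $\|S\|,\|S^{-1}\|,|b|\le e^\Lambda$.

*Proof.* Let $f=e^{-V}$ be isotropic. Define
$$s_0=\lfloor\min V\rfloor,\qquad K_t=\{V\le s_0+t\},\qquad p(t)=e^{-s_0-t}|K_t|.$$
By (T5), $|s_0|\le Cd^2$. We have
$$f=\int_0^\infty e^{-s_0-t}\,\mathbf 1_{K_t}\,dt,\qquad\int_0^\infty p=1,\qquad p\le1.\tag{16}$$
Convexity gives $|K_t|\le(t/d)^d|K_{d+1}|$ for $t\ge d+1$. It follows that $p(t)\le e^{2d-t/2}$ for all $t\ge0$.

Put $j_*=\lceil4d+2\log(1/\varepsilon)\rceil+1$. The levels $t\ge j_*-1$ contribute mass at most $2\varepsilon$ to (16). For $s\ge8d$, the convex set $\{V\le s\}$ contains $B/9$ and has volume at most $e^s$. Hence $K_{j_*}\subset e^\Lambda B$.

For integers $1\le j\le j_*$, let $q_j$ be $\max(p(j),j^{-2})$ rounded up to a power of $2$. Let $v_j=\min(q_j,e^{2d-j/2})$, so that $p(j)\le v_j$. Using $p(j)\le e\int_j^{j+1}p$ and $v_j/q_j\le\min(1,j^2e^{2d-j/2})$, we get
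$$\sum_jq_j\le C,\qquad\sum_j(v_j/q_j)^{1/2}\le Cd.\tag{17}$$
Our codes first record $s_0$ and the $q_j$, at length $\Lambda$.

*Total variation.* The set $\{(x,t):j-1\le t\le j,\ x\in K_t\}\subset\mathbb R^{d+1}$ is convex and has volume at most $e^{s_0+j}v_j$. Use a rescaled Theorem 3 to record it to error $e^{s_0+j}q_j\varepsilon$. By (17), the total length is
$$\sum_j\big[(Cv_j/(q_j\varepsilon))^{d/2}+\Lambda\big]\le(C/\varepsilon)^{d/2}.$$
By (16) and (17), densities with the same record are within $C\varepsilon$ in total variation.

*Uniform densities.* Record the support $K_1$ to relative error $C\varepsilon$ using Theorem 3, and use $h^2\le\mathrm{TV}$.

*Hellinger distance, $d=3$.* Kim and Samworth [KS] prove that a class containing all isotropic members of $\mathcal F_3$ has bracketing entropy at most $C\delta^{-2}$ at Hellinger radius $\delta$. This is the required bound.

*Hellinger distance, $d\ge4$.* Let $i_*$ be the least integer with $4^{-i_*}\le\varepsilon$. For $0\le i\le i_*$, $1\le j\le j_*$ and $t\in2^{-i}\mathbb Z\cap(j-1,j]$, record $K_t$ to error $e^{s_0+j}q_j\,\varepsilon\,2^{5i/6}$. By Theorem 3 and (17), the length is at most
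$$Cd\,(C/\varepsilon)^{(d-1)/2}\sum_i2^{i(1-5(d-1)/12)}+\varepsilon^{-1/2}\Lambda\le(C/\varepsilon)^{(d-1)/2}.$$
The series converges because $d\ge4$.

Suppose $f=e^{-V}$ and $f'=e^{-V'}$ have the same record. By symmetry, consider only points where $u=V'(x)-V(x)>0$. There $(\sqrt f-\sqrt{f'})^2\le f\min(1,u^2/4)$. The points with $u\le2^{-i_*}$ or $V(x)\ge s_0+j_*-1$ contribute at most $C\varepsilon$ to the integral.

For any other point, let $i\ge0$ be least with $2^{-i}<u$. Then $\min(1,u^2/4)\le4^{-i}$. Choose $t\in2^{-i}\mathbb Z$ with $V(x)<s_0+t\le V(x)+2^{-i}$, and put $j=\lceil t\rceil$. Then $x\in K_t\setminus K_t'$ and $f(x)\le e^{2-s_0-j}$. There are $2^i$ values of $t$ for each pair $(i,j)$. So these points contribute at most
$$C\sum_{i,j}4^{-i}\,2^i\,q_j\,\varepsilon\,2^{5i/6}\le C\varepsilon.$$

*Affine images.* By (15) and (16), there is a precision $e^{-\Lambda}$ such that any affine map this close to the identity changes every isotropic $f$ by at most $C\varepsilon$ in total variation. It therefore suffices to record also the entries of $S$ and $b$ to precision $e^{-\Lambda}$, with a larger $\Lambda$. This adds length $\Lambda$. ∎

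**The estimator.** We may assume $n\ge2(d+1)$, since otherwise the claimed rates are bounded below by a constant. Apply the affine map that sends the first $d+1$ samples $X_0,\dots,X_d$ to $0,e_1,\dots,e_d$. Use the remaining samples and (T6) to select among representatives of the parts in Lemma 9. Then map the result back.

The losses are affine invariant and the procedure is equivariant, so we may assume that $f$ is isotropic. Put $R=Cd^2/\varepsilon$. By Chebyshev's inequality and the one-dimensional case of (T5), the following hold with probability at least $1-\varepsilon$:

* $|X_i|\le R$ for all $i\le d$;
* each of these $X_i$ is at distance at least $1/R$ from the affine hull of the other $d$.

On this event the matrix with columns $X_i-X_0$, and its inverse, have norm at most $2\sqrt d\,R$. So the transformed density belongs to the class in Lemma 9.

For a universal $C_0$, the risks are therefore bounded by
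$$\mathbb Eh^2\le C\Big(\varepsilon+\frac{(C_0/\varepsilon)^{(d-1)/2}}n\Big),\qquad\mathbb E\,\mathrm{TV}\le C\Big(\varepsilon+\sqrt{\frac{(C_0/\varepsilon)^{d/2}}n}\Big).$$
Take $\varepsilon=C_0n^{-2/(d+1)}$ in the first bound and $\varepsilon=C_0n^{-2/(d+4)}$ in the second. If this value exceeds $1/2$, the claimed bound is trivial. For (c), note also that $\mathrm{TV}\le2h^2$ between two uniform densities. This proves all the upper bounds. ∎

## 6. Lower bounds

We use the following form of Assouad's lemma. Let $f_S$, $S\subset\{1,\dots,N\}$, be densities, and let $E_1,\dots,E_N$ be disjoint sets. Suppose that, whenever $i\notin S$, we have $h^2(f_S,f_{S\cup\{i\}})\le1/(4n)$, and $E_i$ contributes at least $e_i$ to the loss between these two densities. Then the minimax risk is at least $c\sum_ie_i$, for either loss.

**Parts (a) and (c).** These bounds are due to [KDR]. We include a short proof valid for all $n$.

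Consider a cap of $B$ of height $s\le1/8$, with relative volume $p$ and relative spherical area $q$. If its base has area $a$, then its volume lies between $sa/d$ and $2sa/((d+1)(1-s))$, and its spherical area lies between $a$ and $a/(1-s)$. Hence
$$sq/2\le p\le4sq,\qquad p\le(Cs)^{(d+1)/2}.\tag{18}$$

Take $s=cn^{-2/(d+1)}$ and $N=\lceil1/(2q)\rceil$ independent uniformly random caps. Their total relative volume is at most $1/2$. Let $E_i$ be the part of cap $i$ that lies in no other cap.

A point of cap $i$ lies in another cap with probability at most $(N-1)q\le1/2$. So some choice of caps has $\sum_i|E_i|/|B|\ge Np/2\ge s/8$.

Let $f_S$ be uniform on $B$ with the caps indexed by $S$ removed. Neighboring densities have $h^2\le\mathrm{TV}\le2p\le1/(4n)$, and we may take $e_i=|E_i|/(2|B|)$. The risk is at least $cs$.

**Part (b).** Let $\varepsilon=cn^{-2/(d+4)}$ and $\rho^2=d\varepsilon$, so that $|\rho B|\le(C\varepsilon)^{d/2}$. Let $\gamma$ be the standard Gaussian density. For centers $z_i$, define
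$$b_i(x)=\tfrac12(\rho^2-|x-z_i|^2)_+,\qquad f_S=Z_S^{-1}\,\gamma\,\exp\big(-\max_{i\in S}b_i\big),$$
where the empty maximum is $0$ and $Z_S$ normalizes. Up to a constant, $-\log f_S$ is the maximum of $|x|^2/2$ and some affine functions. So $f_S$ is log-concave.

We have $e^{-d}\le Z_S\le1$. For $c$ small enough it follows that
$$h^2(f_S,f_{S\cup\{i\}})\le Ce^d\rho^4|\rho B|\le(C\varepsilon)^{(d+4)/2}\le\frac1{4n},$$
$$Z_S/Z_{S\cup\{i\}}\le1+e^d\rho^2|\rho B|\le1+\varepsilon/100.$$

Draw the centers from a Poisson process of intensity $1/|\rho B|$ in $3\sqrt d\,B$. Let $E_i$ be the set of points within $(1-\frac1{2d})\rho$ of $z_i$ and farther than $\rho$ from every other center.

Each point of $2\sqrt d\,B$ belongs to $\bigcup_iE_i$ with probability $e^{-1}(1-\frac1{2d})^d\ge1/(2e)$, and this ball has Gaussian measure at least $3/4$. So some choice of centers has $\sum_i\int_{E_i}\gamma\ge1/8$.

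On $E_i$ we have $b_i\ge\varepsilon/4$. For $i\notin S$ this gives $f_S\ge\gamma$ and $f_{S\cup\{i\}}\le(1-\varepsilon/10)f_S$ on $E_i$. Thus we may take $e_i=\frac{\varepsilon}{20}\int_{E_i}\gamma$, and the total variation risk is at least $c\varepsilon$. This completes the proof of Theorem 1. ∎

**Proof of Corollary 2.** The MLE is supported on the convex hull of the sample. We use the classical estimate of the volume that the hull misses. Let $f$ be uniform on $B$, and let $s=\min(1/(8d),\,cn^{-2/(d+1)})$.

By (18), a given cap of height $s$ contains no sample point with probability at least $1/2$. So every $x\in B$ with $|x|>1-s$ lies outside the hull with probability at least $1/2$. These points have mass at least $ds/2$. Hence
$$\mathbb E\,h^2(\hat f_{\mathrm{MLE}},f)\ge c\min\big(1,\ d\,n^{-2/(d+1)}\big).$$
For $\varepsilon\le c$, the MLE thus needs $(cd/\varepsilon)^{(d+1)/2}$ samples, whereas $(C/\varepsilon)^{(d+1)/2}$ suffice by Theorem 1. ∎
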